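\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\defi}{\stackrel{\mathrm{def}}{=}}

\title{Two random elements mix $\SL_N(q)$ in optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a fixed prime power and let $x,y$ be uniformly random elements of $G=\SL_N(q)$. We prove that the lazy random walk driven by $x$ and $y$ becomes uniform, in the $\ell^\infty$ sense, after $O(\log|G|)$ steps, with probability arbitrarily close to $1$. Both the order of magnitude and the number of generators are optimal. The reason is a spectral bound: the gap in every irreducible representation of level $k$ is at least a constant times $k/N$. We also show that the Cayley graph expands all sets of size at most $|G|^{1-\delta}$, and that two random elements of $\GL_N(q)$ have a uniform spectral gap in each non-trivial stable irreducible representation. In particular, their Schreier graph on the non-zero vectors is an expander, which answers a question of Ernst-West, Puder and Seidel.
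\end{abstract}

\section{Introduction}\label{sec:intro}

A prime power $q$ is fixed once and for all, and all constants may depend on it. We write $V=\fq^{\,N}$ and $G=\SL_N(q)$, and let $N\to\infty$.

The ring of stable characters of $\GL_\bullet(q)$ was described in \cite{EPSh} with a view to word measures. One of the aims of the study of word measures, in turn, is to understand the spectral gap of random generators \cite{EPSe}. The stable theory concerns characters of bounded level and words that are short compared with $N$. Mixing in $G$ involves characters of all levels and words of length about $N^2$. This paper shows how to pass from the first regime to the second.

\subsection*{The Laplacian and the random walk}

\begin{defn}
For elements $a,b$ of a finite group, consider the following elements of its group algebra:
\[
\Delta_{a,b}\defi 4-a-a^{-1}-b-b^{-1},\qquad \mu_{a,b}\defi 1-\tfrac18\Delta_{a,b}.
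\]
The smallest eigenvalue of $\Delta_{a,b}$ in a unitary representation $\pi$ is denoted $\gap_{a,b}(\pi)$.
\end{defn}

Thus $\langle\Delta_{a,b}f,f\rangle=\|af-f\|^2+\|bf-f\|^2$, and $\mu_{a,b}$ is both a positive semidefinite contraction and the step distribution of the lazy random walk. For $x,y\in G$, the distance of this walk from the uniform distribution at time $t$ is
\[
d_{x,y}(t)\defi\max_{h\in G}\left|\,|G|\,\mu_{x,y}^t(h)-1\right|.
\]
This bounds the total variation distance from above. After $t$ steps the walk is supported on at most $5^t$ elements, so it cannot mix, in either sense, in $o(\log|G|)=o(N^2)$ steps.

\subsection*{Levels and stable representations}

\begin{defn}[\cite{GLT}]
The \textbf{level} of an irreducible representation (irrep) of $G$ is the least $k$ for which it occurs in $\ell^2(V^k)$.
\end{defn}

The level lies between $0$ and $N$, and vanishes only for the trivial irrep. Let $X_k\subseteq V^k$ be the set of linearly independent $k$-tuples. For $k<N$, the orbits of $G$ and of $\GL_N(q)$ on $V^k$ coincide, and each of them is isomorphic to $X_j$ for some $j\le k$. Every stable irrep of $\GL_\bullet(q)$ occurs in $\ell^2(X_k)$ for some $k$ independent of $N$ \cite{EPSh}.

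\subsection*{The main results}

\begin{theorem}\label{thm:main}
For every $\eta>0$ there are $\varepsilon,C>0$ with the following property. Let $N$ be large and let $x,y\in G$ be independent and uniformly random. Then with probability at least $1-\eta$:
\begin{enumerate}
\item every irrep $\pi$ of $G$ of level $k$ satisfies $\gap_{x,y}(\pi)\ge\varepsilon k/N$;
\item $d_{x,y}(t)\le q^{-N}$ for all $t\ge C\log|G|$.
\end{enumerate}
\end{theorem}

The central step is an isoperimetric inequality in the Cayley graph.

\begin{theorem}\label{thm:small}
For all $\delta,\eta>0$ there is $\varepsilon>0$ such that, for large $N$, a uniformly random pair $x,y\in G$ satisfies the following with probability at least $1-\eta$:
\[
|xS\setminus S|+|yS\setminus S|\ge\varepsilon|S|\qquad\text{for all } S\subseteq G \text{ with } |S|\le|G|^{1-\delta}.
\]
\end{theorem}

This inequality is deduced from a statement about stable representations only.

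\begin{theorem}\label{thm:stable}
For every $k\ge1$ there is $\varepsilon>0$ with the following property. Let $x,y$ be independent and uniformly random, either in $\GL_N(q)$ or in $\SL_N(q)$, and put $x'=yxy^{-1}$. With probability tending to $1$,
\[
6\Delta_{x,y}\ge\Delta_{x,x'}\ge\varepsilon
\]
on the orthogonal complement of the $G$-invariant functions in $\ell^2(V^k)$.
\end{theorem}

The case $k=1$ says that the $4$-regular random Schreier graphs of $\GL_N(q)$ on $V\setminus\{0\}$ are expanders. This was among the open questions of \cite{EPSe}.

In bounded rank, two random elements of a finite simple group of Lie type generate an expander \cite{BG,BGGT}. In unbounded rank, expanding generating sets of bounded size exist \cite{Kas}, and about $N$ random elements of $G$ generate an expander \cite{Sab}. The work closest to ours is that of Eberhard and Jezernik \cite{EJ}. They prove expansion on $k$-tuples of vectors for $q^{Ck^3}$ random generators. They also bound the diameter by $N^{O(1)}$ for $q^C$ random generators, and for three when $q$ is prime; see \cite{GHS,Ebe} for extensions. These diameter bounds give polynomial mixing times with unspecified exponents. We know of no published polynomial bound for two random generators.

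Our results do not show that the Cayley graph is an expander. At levels $k$ with $k\to\infty$ and $k=o(N)$, our lower bounds on the gap tend to $0$. Note also that the constants in Theorems \ref{thm:main} and \ref{thm:small} depend on $\eta$.

The main idea is to compare several random pairs. If $t$ commutes with $x$, then $(x,yt)$ has the same law as $(x,y)$, and the two pairs share the subgroup $\langle x,x'\rangle$. (This is a finite analog of the twist flows of \cite{Gol}.) The values of a word at the two pairs differ by a product of conjugates of $t^{\pm1}$. When $t-1$ has bounded rank, Theorem \ref{thm:stable} randomizes each conjugate in $O(N)$ steps, and $O(N)$ random conjugates fill $G$. So only a few of the twisted pairs can have a small, almost invariant set, and by symmetry the original pair is unlikely to have one.

\subsubsection*{Paper organization and notation}

Section \ref{sec:proofs} proves Theorems \ref{thm:stable}, \ref{thm:small} and \ref{thm:main}, in this order. Section \ref{sec:cor} collects some consequences, and Section \ref{sec:sym} compares our setting with that of the symmetric groups.

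Vectors are columns, so $V^k$ is the space of $N\times k$ matrices. Groups act on functions by $(gf)(u)=f(g^{-1}u)$, and $\ell^2_0$ denotes the functions of sum zero. The Fourier transform identifies $\ell^2(V)$ and $\ell^2(V^*)$ as representations. We use the bounds $q^{N^2}/(4q)\le|G|\le q^{N^2}$.

\section{Proof of the main results}\label{sec:proofs}

We first record the averages of some stable class functions (compare \cite[\S3]{EPSh}).

\begin{lem}\label{lem:kernel}
Let $x$ be uniform in $\GL_N(q)$ or in $\SL_N(q)$.
\begin{enumerate}
\item For $m<N$ and $B\in\GL_m(q)$, the expected number of $u\in X_m$ with $xu=uB$ is $1$.
\item For $0\ne p\in\fq[T]$ of degree less than $N$, the expectation of $|\ker p(x)|$ is the number of monic divisors of $p$ that are prime to $T$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item holds because $xu$ is uniform in $X_m$. For the second, sort the vectors $v\in\ker p(x)$ by their minimal polynomial, and apply the first item to $u=(v,xv,\ldots,x^{m-1}v)$ and a companion matrix.
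\end{proof}

Call $x$ \textbf{$b$-tame} if $\dim\ker p(x)\le\sqrt N$ for every non-zero $p$ of degree at most $b$. For fixed $b$, Markov's inequality shows that $x$ is $b$-tame with probability tending to $1$.

\subsection{Stable representations}

We fix $x$ and use only the randomness of $y$, so powers of $x$ provide many words at no cost. This is a variant of a trick from \cite{BBS}. The method of exposing trajectories one query at a time comes from \cite{BS,FJRST}, and in the linear setting from \cite{EJ}. Write $\fix(W)$ for the number of fixed points of $W$ in $X_k$.

\begin{lem}\label{lem:words}
For all $k,R\ge1$ there is $b$ with the following property. Let $x$ be $b$-tame, let $y$ be uniform in $\GL_N(q)$ or in $\SL_N(q)$, and let
\[
W=x^{i_\ell}y^{e_\ell}\cdots x^{i_1}y^{e_1},\qquad 1\le\ell\le N/(2k),
\]
where $e_j=\pm1$, where $0<|i_j|\le R$ for $j<\ell$, and where $|i_\ell|\le8kR$. Then
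\begin{equation}\label{eq:crude}
\E\fix(W)\le q^{4k^2\ell+O_k(\sqrt N)}.
\end{equation}
If moreover $|i_\ell|>3(k+1)R$, then
\begin{equation}\label{eq:fine}
\E\fix(W)\le1+q^{4k^2\ell-N+O_k(\sqrt N)}.
\end{equation}
\end{lem}

\begin{proof}
Choose $u=(u_1,\ldots,u_k)\in X_k$ uniformly, so that $\E\fix(W)\le q^{kN}\Prob(Wu=u)$. Put $i_0=0$ and $v_{0,a}=u_a$. The \emph{query} $(j,a)$, for $1\le j\le\ell$ and $1\le a\le k$, has time $j$, sign $e_j$, input $x^{i_{j-1}}v_{j-1,a}$, and output
\[
v_{j,a}=y^{e_j}x^{i_{j-1}}v_{j-1,a}.
\]
Then $Wu=u$ means that $v_{\ell,a}=x^{-i_\ell}u_a$ for all $a$. We expose the vectors $v_{j,a}$ in lexicographic order.

Queries are declared free or forced recursively. The \emph{known vectors} for $y^e$ are the inputs of earlier free queries of sign $e$ and the outputs of earlier free queries of sign $-e$. They are linearly independent, and $y^e$ maps them to the known vectors for $y^{-e}$. A query of sign $e$ is \emph{forced} if its input lies in the span of the known vectors for $y^e$, and is \emph{free} otherwise. All queries of time $1$ are free. Call $v_{j,a}$ free if $j=0$ or if the query $(j,a)$ is free. Given the past, a free vector is uniform outside a subspace of dimension at most $k\ell$. So it takes each value with probability at most
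\begin{equation}\label{eq:atom}
(q^N-q^{k\ell})^{-1}\le2q^{-N}.
\end{equation}

\emph{Relations.} Consider the free $\fq[T^{\pm1}]$-module with one basis symbol $[j,a]$ for each free $v_{j,a}$. It maps to $V$, with $T$ acting as $x$, and we call an element of the kernel a \emph{relation}. The \emph{degree} of an element of this module is the largest absolute value of an exponent of $T$ in it.

We lift all inputs and outputs to this module. A free vector lifts to its symbol. The input of $(j,a)$ lifts to $T^{i_{j-1}}$ times the lift of $v_{j-1,a}$. The input of a forced query is a unique $\fq$-combination of known vectors, and we lift its output to the same combination of the lifts of their images. By induction, the lift of $v_{j,a}$ involves no symbol later than $[j,a]$, and its coefficients on the symbols of time $j$ lie in $\fq$.

A \emph{collision} is a forced query $(j,a)$ for which $v_{j-1,a}$ is free; necessarily $j\ge2$. It yields a relation: the lift of its input, minus the corresponding combination of lifts of known vectors. This relation involves no symbol of time $j$ or later, and its part of time $j-1$ has the form
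\[
T^{i_{j-1}}\Big([j-1,a]+\sum_{a'<a}\alpha_{a'}[j-1,a']\Big)+\sum_{a'}\beta_{a'}[j-1,a'],\qquad\alpha_{a'},\beta_{a'}\in\fq.
\]
Assign to this collision the column $[j-1,a]$. The resulting square matrix of all collision relations is block triangular with respect to time. Each diagonal block is $T^{i_{j-1}}$ times a unitriangular matrix, plus a constant matrix, and is non-singular because $i_{j-1}\ne0$. Hence \emph{the collision relations are linearly independent}.

A \emph{restart} is a free query $(j,a)$ for which $v_{j-1,a}$ is not free. At any moment there have been no more restarts than collisions. The lift of a new known vector has degree at most $R$, except at a restart, where the maximal degree can grow by at most $R$. So, as long as there have been at most $k$ collisions, all known vectors and all outputs have lifts of degree at most $R_0\defi(k+1)R$.

\emph{Finding independent relations.} If there are more than $k$ collisions, we select the relations of the first $k+1$. Otherwise, assume $Wu=u$, which gives the $k$ \emph{closing relations}
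\[
T^{-i_\ell}[0,a]-(\text{lift of }v_{\ell,a}).
\]
For \eqref{eq:crude}, select one relation for each $a$: that of the first collision of the form $(j,a)$ if there is one, and the closing relation if there is none. In the latter case the relation contains $[\ell,a]$, which appears in no other selected relation. So we have $k$ independent relations.

For \eqref{eq:fine}, suppose first that there is no collision. Then all queries are free, and by \eqref{eq:atom} this case contributes at most $(1-q^{k\ell-N})^{-k}=1+O_k(q^{k\ell-N})$ to $\E\fix(W)$. If there is a collision, select the relation of the first one, say $(j,a)$, together with all $k$ closing relations. Consider their determinant on the columns $[0,1],\ldots,[0,k],[j-1,a]$. It equals
\[
\sum_{r=0}^kT^{-(k-r)i_\ell}c_r(T),
\]
where $c_r$ has degree at most $(r+1)R_0$, and $c_0\ne0$ is the coefficient of $[j-1,a]$ in the collision relation. Since $|i_\ell|>3R_0$, we have $r|i_\ell|>(r+2)R_0$ for $r\ge1$, so no other term shares a monomial with the term $r=0$. Thus we have $k+1$ independent relations.

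\emph{The union bound.} In every case the selected relations are determined by the set of free queries and by the coefficient vectors of at most $2k+1$ forced queries: one preceding each relevant restart, and at most one more for each relation. This leaves at most $2^{k\ell}q^{(2k+1)k\ell}\le q^{4k^2\ell}$ possibilities.

Fix one possibility, with $s\le k+1$ independent relations, all of degree at most $8kR$. Gaussian elimination without division gives $s$ consequences of these relations with distinct last symbols and of degree at most $2^k\cdot8kR$. Take $b=2^{k+4}kR$. Given the past, each consequence confines its last free vector to a coset of $\ker p(x)$, for some $p\ne0$ of degree at most $b$. By \eqref{eq:atom} and tameness, this possibility has probability at most $(2q^{\sqrt N-N})^s$. Summing and multiplying by $q^{kN}$ gives both estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
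The first inequality follows from $\|x'f-f\|\le\|xf-f\|+2\|yf-f\|$. Each $X_j$ with $j\le k$ is a quotient of $X_k$, so for the second it suffices to work on $\ell^2_0(X_k)$. All operators below act on this space.

Let $R\ge3$ be a constant, chosen below. We may fix $x$ and assume that it is tame enough for Lemma \ref{lem:words} with $2R$ in place of $R$. Put
\[
Q=\sum_{0<|i|<R}\frac{R-|i|}{R(R-1)}\,x^i,\qquad Q'=yQy^{-1},\qquad M=QQ',\qquad Z=x^{(6k+8)R}.
\]
The coefficients of $Q$ sum to $1$, and each is at most $1/R$. On the $e^{\mathrm{i}\vartheta}$-eigenspace of $x$, where $|\vartheta|\le\pi$, the operator $Q$ acts as $(RF(\vartheta)-1)/(R-1)$, with $F(\vartheta)=|R^{-1}\sum_{j=0}^{R-1}e^{\mathrm{i}j\vartheta}|^2$. Hence $-\frac12\le Q\le1$. Moreover, $1-F(\vartheta)$ is at least an absolute constant times $\min(1,R^2\vartheta^2)$. So there is $\gamma>0$, depending on $k$ \emph{but not on $R$}, such that
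\begin{equation}\label{eq:QZ}
1-Q\ge\gamma\,(Z-1)^*(Z-1).
\end{equation}

\emph{Decay of $M^n$.} Let $\Phi_n=\E_y\|M^n\|^2$, in the Hilbert--Schmidt norm. The operator $M^nM^{*n}$ is the average of $w\tilde w^{-1}$ over two independent random words of the form
\[
x^{a_1}yx^{b_1}y^{-1}\cdots x^{a_n}yx^{b_n}y^{-1},\qquad 0<|a_j|,|b_j|<R.
\]
All letters $y^{\pm1}$ in $w\tilde w^{-1}$ cancel with probability at most $R^{1-2n}$. Otherwise both $w\tilde w^{-1}$ and $Zw\tilde w^{-1}$ are conjugate to words as in Lemma \ref{lem:words}, with parameter $2R$ and $\ell\le4n$, and the second one satisfies the hypothesis of \eqref{eq:fine}.

Let $0<\alpha\le1/(100k^2)$ be so small that $q^{17k^2\alpha}<(1+\gamma)^{1/(64k^2)}$. Now choose $R\ge q^{(k+1)/\alpha}$, and put $n_0=\lceil\alpha N\rceil$ and $n_1=\lfloor N/(32k^2)\rfloor$. For $n\ge n_0$ we have $q^{kN}R^{1-2n}\le q^{-N}$. The trace of $W$ on $\ell^2_0(X_k)$ is $\fix(W)-1$, so for large $N$,
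\begin{equation}\label{eq:traces}
\Phi_{n_0}\le q^{17k^2\alpha N},\qquad \E_y\tr(ZM^nM^{*n})\le q^{-N/3}\quad(n_0\le n\le n_1).
\end{equation}
As $-\frac12\le Q\le1$, we have $1-Q^2\ge\frac12Q(1-Q)Q$. For $n_0\le n<n_1$, this and \eqref{eq:QZ}, \eqref{eq:traces} give
\[
\Phi_n-\Phi_{n+1}\ \ge\ \E_y\left(\|Q'M^n\|^2-\|QQ'M^n\|^2\right)\ \ge\ \frac\gamma2\,\E_y\|(Z-1)M^{n+1}\|^2\ \ge\ \gamma\left(\Phi_{n+1}-q^{-N/3}\right).
\]
Since $n_1-n_0\ge N/(64k^2)$, we get
\[
\Phi_{n_1}\le(1+\gamma)^{n_0-n_1}\Phi_{n_0}+q^{-N/3}\le e^{-cN}
\]
for some constant $c>0$. By Markov's inequality, there is a constant $\lambda_0\in(\frac34,1)$ such that, with probability tending to $1$, the spectral radius of $M$ is less than $\lambda_0^2$.

\emph{From $M$ to the Laplacian.} We use an identity of Ihara--Bass type (compare \cite{BC}). For $\lambda\ge\lambda_0$ we have $1+Q/\lambda\ge\frac13$, and the same holds for $Q'$. The self-adjoint operator
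\[
H(\lambda)\defi(1+Q/\lambda)^{-1}+(1+Q'/\lambda)^{-1}-1=(1+Q/\lambda)^{-1}\left(1-M/\lambda^2\right)(1+Q'/\lambda)^{-1}
\]
is therefore invertible for all $\lambda\ge\lambda_0$. It tends to the identity as $\lambda\to\infty$, so $H(\lambda_0)$ is positive definite. Let $f$ be a unit vector and put $\sigma=\langle\Delta_{x,x'}f,f\rangle^{1/2}$. Then $\|Qf-f\|\le R\sigma$, so
\[
\Big\|(1+Q/\lambda_0)^{-1}f-\frac{\lambda_0}{\lambda_0+1}f\Big\|\le\frac{3R\sigma}{\lambda_0+1},
\]
and likewise for $Q'$. Hence $0<\langle H(\lambda_0)f,f\rangle\le(\lambda_0-1+6R\sigma)/(\lambda_0+1)$, that is, $\sigma>(1-\lambda_0)/(6R)$.
\end{proof}

\subsection{Twisting and small sets}

\begin{defn}
Elements $t_1,\ldots,t_m\in G$ are \textbf{disjoint twists of size at most $J$} for $x$ if they commute with $x$ and there is a decomposition $V=V_1\oplus\cdots\oplus V_m\oplus V'$, with $1\le\dim V_i\le J$, such that $t_i-1$ restricts to an automorphism of $V_i$ and vanishes on the other summands.
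\end{defn}

\begin{lem}\label{lem:twists}
For all $L\ge1$ and $\eta>0$ there is $J$ such that, for large $N$, a uniform $x\in G$ has $L$ disjoint twists of size at most $J$ with probability at least $1-\eta$.
\end{lem}

\begin{proof}
Let $p$ range over the monic irreducible polynomials of degree between $2$ and a constant $d$. Write $|p|=q^{\deg p}$ and
\[
Y_p=\frac{|\ker p(x)|-1}{|p|-1}\in\mathbb{Z}_{\ge0},\qquad m_p=\frac1{|p|-1}.
\]
Lemma \ref{lem:kernel}(1), applied to matrices with one or two companion blocks, gives $\E Y_p=m_p$, $\E Y_p(Y_p-1)=m_p^2$, and $\E Y_pY_{p'}=m_pm_{p'}$ for $p\ne p'$. So $\sum Y_p$ has mean and variance $\sum m_p$, which tends to infinity with $d$, whereas $\sum m_p^2$ stays bounded. The number of $p$ with $Y_p>0$ is at least $\sum Y_p-\sum Y_p(Y_p-1)$. For $d$ large enough, it is thus at least $L$ with probability at least $1-\eta/2$.

Let $V_p$ be the $p$-primary component of $V$. If $\dim V_p>J$, then $\dim\ker p(x)^J\ge J$, which has probability at most $(J+1)q^{-J}$ by Lemma \ref{lem:kernel}(2). Choose $J$ so that these probabilities sum to at most $\eta/2$.

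Suppose $V_p\ne0$. By Hensel's lemma, the local $\fq$-algebra generated by $x|_{V_p}$ contains an extension field of $\fq$ with $|p|$ elements. As $\deg p\ge2$, this field has an element other than $1$ whose norm is $1$. Let $t_p$ act by this element on $V_p$, and trivially on the other primary components of $V$. Any $L$ of the elements $t_p$ are as required.
\end{proof}

Larsen and Tiep \cite[Thm.~A]{LT} prove that there is an absolute constant $c>0$ such that
\[
|\chi(g)|\le\chi(1)^{1-c\log|g^G|/\log|G|}
\]
for every finite quasisimple group $G$ of Lie type, every irreducible character $\chi$ and every $g\in G$. We need the following consequence for $G=\SL_N(q)$, $N\ge3$.

\begin{lem}\label{lem:classes}
There is a constant $C_0$ such that a product of at least $C_0N$ independent uniform elements of conjugacy classes of $G$, each of size at least $q^N$, takes every value with probability at most $q^{N+1}/|G|$.
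\end{lem}

\begin{proof}
By Frobenius' formula, the probability is at most $|G|^{-1}\sum_\chi\chi(1)^2\prod_j|\chi(g_j)/\chi(1)|$, where the $g_j$ represent the classes. Each ratio is at most $\chi(1)^{-c/N}$, so with $C_0=2/c$ each summand is at most $1$. Finally, $\GL_N(q)$ has at most $q^N$ conjugacy classes, so $G$ has at most $q^{N+1}$.
\end{proof}

For a non-empty subset $S$ of a finite group, write $\partial_g(S)=|gS\setminus S|/|S|$. This quantity is subadditive in $g$, and $\partial_{g^{-1}}=\partial_g$. The next lemma is a standard change-of-measure estimate.

\begin{lem}\label{lem:stay}
Let $\nu$ be a symmetric probability measure on a finite group, with $\nu(1)\ge\frac12$. If $\sum_g\nu(g)\partial_g(S)\le\varepsilon$, then for every $\tau\ge1$ the function $\nu^\tau1_S$ is at least $e^{-8\varepsilon\tau}$ on at least three quarters of $S$.
\end{lem}

\begin{proof}
Let $e(a)$ be the probability that one step of the $\nu$-walk from $a\in S$ leaves $S$. Modify the walk so that it stays put instead of leaving $S$. The modified kernel is symmetric, so it preserves the uniform measure on $S$. At the point $a$, its relative entropy with respect to the original kernel is
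\[
(\nu(1)+e(a))\log\frac{\nu(1)+e(a)}{\nu(1)}\le2e(a).
\]
By Jensen's inequality, the non-negative number $-\log(\nu^\tau1_S)(a)$ is at most the relative entropy of the two laws of the $\tau$-step path from $a$. Its average over $a\in S$ is therefore at most $2\varepsilon\tau$. Now apply Markov's inequality.
\end{proof}

\begin{prop}\label{prop:twist}
For all $m,J\ge1$ and $\gamma>0$ there is $\varepsilon>0$ such that the following holds for large $N$. Let $x,y\in G$ and $x'=yxy^{-1}$, and assume that $\Delta_{x,x'}\ge\gamma$ on the orthogonal complement of the $G$-invariants in $\ell^2(V^{2mJ})$. Let $t_1,\ldots,t_m$ be disjoint twists of size at most $J$ for $x$. If non-empty sets $S_1,\ldots,S_m\subseteq G$ satisfy $\partial_x(S_i)+\partial_{yt_i}(S_i)\le\varepsilon$ for every $i$, then
\[
|S_1|\cdots|S_m|\ge|G|^{m-2}.
\]
\end{prop}

\begin{proof}
Implied constants may depend on $m$, $J$ and $\gamma$. We work in $G^m$ and identify $G$ with the diagonal. Put
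\[
\mathbf t=(t_1,\ldots,t_m),\qquad\mathbf y=y\mathbf t,\qquad S=S_1\times\cdots\times S_m,\qquad\nu=\mu_{x,x'}.
\]

\emph{The orbit of $\mathbf t$.} Let $O$ be the orbit of $\mathbf t$ under conjugation by the diagonal. It is contained in $\mathcal C=t_1^G\times\cdots\times t_m^G$. Put $n=\sum\dim V_i\le mJ$. The stabilizer of $\mathbf t$ preserves $\bigoplus V_i$ and $V'$, so
\[
|O|\ge|G|\,q^{-n^2-(N-n)^2}=q^{2nN-O(1)}.
\]
The same argument shows that $|t_i^G|\ge q^N$ for large $N$. On the other hand, there are at most $q^{2jN}$ matrices of rank $j$, so $|\mathcal C|\le q^{2nN}$. Thus $2|\mathcal C|/|O|\le\kappa$ for a constant $\kappa$.

Choose a basis of $\bigoplus V_i$, and the dual covectors vanishing on $V'$. An element of $G$ fixing all of these commutes with $\mathbf t$. So $O$ is a quotient of an orbit in $V^n\times(V^*)^n$, and $\ell^2(O)$ embeds in $\ell^2(V^{2mJ})$. Choose $\tau=O(N)$ with $(1-\gamma/8)^\tau\le q^{-2mJN}\le1/|O|$. If $u$ has law $\nu^\tau$ or $\nu^{2\tau}$, then
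\begin{equation}\label{eq:orbit}
\Prob(uou^{-1}=o')\le2/|O|\le\kappa/|\mathcal C|\qquad\text{for all }o,o'\in O.
\end{equation}
Let $A=\nu^\tau\mathbf y\nu^\tau$ and $s=\lceil C_0N\rceil$. We estimate
\[
\rho\defi|S|^{-1}\left\langle(AA^*)^s1_S,1_S\right\rangle
\]
in two ways.

\emph{Lower bound.} We have $\partial_x(S)+\partial_{\mathbf y}(S)\le m\varepsilon$. Every $t_i$ commutes with $x$, so $x'=\mathbf yx\mathbf y^{-1}$, and hence $\partial_{x'}(S)\le2m\varepsilon$. It follows that $\sum_g\nu(g)\partial_g(S)\le m\varepsilon$. By Lemma \ref{lem:stay}, the function $h=\nu^\tau1_S$ is at least $e^{-8m\varepsilon\tau}$ on a set $S'\subseteq S$ with $|S'|\ge\frac34|S|$. Assuming $m\varepsilon\le\frac14$, we get
\[
|\mathbf yS'\cap S'|\ge2|S'|-|\mathbf yS\cup S|\ge\tfrac14|S|.
\]
So $\langle A1_S,1_S\rangle=\langle\mathbf yh,h\rangle\ge\frac14e^{-16m\varepsilon\tau}|S|$. By Cauchy--Schwarz, and by Jensen's inequality for the spectral measure of $AA^*$,
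\begin{equation}\label{eq:lower}
\rho\ge\left(\tfrac14e^{-16m\varepsilon\tau}\right)^{2s}.
\end{equation}

\emph{Upper bound.} The measure $(AA^*)^s$ is the law of
\[
\mathbf w=u_0\,\mathbf y\,u_1\,\mathbf y^{-1}u_2\cdots u_{2s-1}\,\mathbf y^{-1}u_{2s},
\]
where the $u_j$ are independent diagonal elements, each of law $\nu^\tau$ or $\nu^{2\tau}$. Substitute $\mathbf y=(y\mathbf ty^{-1})y$ and $\mathbf y^{-1}=\mathbf t^{-1}y^{-1}$, and move all diagonal factors to the right. This gives
\[
\mathbf w=c_1c_2^{-1}\cdots c_{2s-1}c_{2s}^{-1}\cdot w,\qquad c_j=(p_ju_{j-1})\,o_j\,(p_ju_{j-1})^{-1}.
\]
Here $w$ is diagonal, $o_j\in O$ is $y\mathbf ty^{-1}$ or $\mathbf t$, and $p_j$ is a diagonal element determined by $u_0,\ldots,u_{j-2}$. Apply \eqref{eq:orbit} to $u_{j-1}$ conditionally on the earlier $u$'s. We find that the law of $(c_1,\ldots,c_{2s})$ is at most $\kappa^{2s}$ times the uniform measure on $\mathcal C^{2s}$.

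Under that uniform measure the $m$ coordinates are independent, and Lemma \ref{lem:classes} applies to each. So $c_1c_2^{-1}\cdots c_{2s}^{-1}$ takes each value with probability at most $\kappa^{2s}(q^{N+1}/|G|)^m$. Summing over the $|G|$ possible values of $w$, we see that $\mathbf w$ takes each value with probability at most $e^{O(N)}|G|^{1-m}$. Therefore
\begin{equation}\label{eq:upper}
\rho\le e^{O(N)}|G|^{1-m}|S|.
\end{equation}
Together, \eqref{eq:lower} and \eqref{eq:upper} give $|S|\ge|G|^{m-1}e^{-O(N)-O(\varepsilon N^2)}$, which is at least $|G|^{m-2}$ when $\varepsilon$ is small and $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Choose integers $m>2/\delta$ and $L\ge3m/\eta$. Take $J$ from Lemma \ref{lem:twists} for $L$ and $\eta/3$. Let $\gamma$ be the constant of Theorem \ref{thm:stable} for $k=2mJ$, and take $\varepsilon$ from Proposition \ref{prop:twist}. Call a pair $(x,y)$ \emph{bad} if it violates the conclusion of the theorem with this $\varepsilon$.

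Let $\mathcal X$ be the set of $x$ that have $L$ disjoint twists of size at most $J$, and fix such twists $t_i(x)$ for each $x\in\mathcal X$. Suppose $x\in\mathcal X$ and $(x,y)$ satisfies the conclusion of Theorem \ref{thm:stable}. Then fewer than $m$ of the $L$ pairs $(x,yt_i(x))$ are bad, because $m(1-\delta)<m-2$. But given $x$, each $yt_i(x)$ is uniform in $G$. Hence
\[
L\cdot\Prob\big(x\in\mathcal X,\ (x,y)\text{ is bad}\big)=\sum_{i=1}^L\Prob\big(x\in\mathcal X,\ (x,yt_i(x))\text{ is bad}\big)\le m+L\cdot o(1).
\]
So $(x,y)$ is bad with probability at most $2\eta/3+o(1)$.
\end{proof}

We use Theorem \ref{thm:small} in the following spectral form. The deduction is the usual spectral profile argument \cite{GMT}.

\begin{prop}\label{prop:count}
For all $\delta,\eta>0$ there is $\varepsilon_0>0$ such that, for large $N$ and with probability at least $1-\eta$, the operator $\Delta_{x,y}$ on $\ell^2(G)$ has at most $|G|^\delta$ eigenvalues in $[0,\varepsilon_0]$, counted with multiplicity.
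\end{prop}

\begin{proof}
Write $\Delta=\Delta_{x,y}$ and $\mu=\mu_{x,y}$. Assume that the conclusion of Theorem \ref{thm:small} holds for sets of size at most $s=|G|^{1-\delta/2}$. If $f\ge0$ is supported on at most $s$ points, then integration over the level sets of $f^2$ gives
\[
\varepsilon\|f\|^2\le\sum_{g\in\{x,y\}}\|f^2-(gf)^2\|_1\le2\sqrt2\,\|f\|\,\langle\Delta f,f\rangle^{1/2}.
\]
Let $p$ be a probability vector with $\|p\|^2\ge4/s$, and put $f=\max(p-1/s,0)$. Then $f$ is supported on at most $s$ points, and $\|f\|^2\ge\|p\|^2-2/s\ge\frac12\|p\|^2$. So $\langle\Delta p,p\rangle\ge\langle\Delta f,f\rangle\ge\varepsilon^2\|p\|^2/16$, and
\[
\|\mu p\|^2\le\langle\mu p,p\rangle\le(1-\varepsilon^2/128)\|p\|^2.
\]
Thus $\sum_h\mu^t(h)^2\le4/s$ for $t=\lceil128\varepsilon^{-2}\log|G|\rceil$. Equivalently, the trace of $\mu^{2t}$ on $\ell^2(G)$ is at most $4|G|^{\delta/2}$. The number of eigenvalues in question is at most $4|G|^{\delta/2}(1-\varepsilon_0/8)^{-2t}$, which is at most $|G|^\delta$ for small $\varepsilon_0$ and large $N$.
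\end{proof}

\subsection{Representations of arbitrary level}

Proposition \ref{prop:count} handles irreps of level proportional to $N$, by the multiplicity argument of \cite{SX}. An eigenfunction of lower level $k$ will be raised to a tensor power of order $N/k$. To control this tensor power we need two ingredients. The first is that an almost invariant random subspace is spread out. It rests on the well-known dimension expansion of random matrices.

\begin{lem}\label{lem:dimexp}
With probability tending to $1$, a uniform pair $x,y\in G$ has the following property, both on $V$ and on $V^*$: every subspace $U$ of dimension $d\le N/20$ satisfies $\dim(U+gU)\ge\frac54d$ for some $g\in\{x,y\}$.
\end{lem}

\begin{proof}
If the property fails for $U$, then $d\ge1$ and $U+xU+yU$ lies in a subspace $U'$ of dimension $e=\lfloor3d/2\rfloor$. There are at most $q^{eN}$ such pairs $U\le U'$. For each of them, the probability that $xU,yU\le U'$ is at most $q^{2d(e-N)}$. The total is at most $\sum_{d\ge1}q^{-dN/4}$. The same proof applies to $V^*$.
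\end{proof}

\begin{lem}\label{lem:spread}
Let $x,y$ be as in Lemma \ref{lem:dimexp}, and let $\theta>0$. Let $Z$ be a random $k$-dimensional subspace of $V$ or of $V^*$. Assume that for $g\in\{x,y\}$, the laws of $Z$ and $gZ$ are at total variation distance at most $\sigma$, where $\sigma^2\le\theta k/(500N)$. Then for every subspace $U$,
\[
\E\dim(Z\cap U)\le k\left(\theta/2+\sqrt{20\dim U/N}\right).
\]
\end{lem}

\begin{proof}
The argument is modelled on the Harder--Narasimhan filtration. The function $\varphi(U)=\E\dim(Z\cap U)$ satisfies
\[
\varphi(U+U')+\varphi(U\cap U')\ge\varphi(U)+\varphi(U'),\qquad\varphi(gU)\ge\varphi(U)-k\sigma\quad(g=x,y).
\]
Put $\psi(d)=k\sqrt{20d/N}$. Let $U$ maximize $\varphi(U)-\psi(\dim U)$, write $d=\dim U$, and suppose the maximum exceeds $\theta k/2$. As $\varphi(U)\le\min(d,k)$, we have $\theta k/2<d<N/20$. Choose $g\in\{x,y\}$ with $\dim(U+gU)=d+e$ and $e\ge d/4$. Then $\dim(U\cap gU)=d-e$. Comparing $U$ with these two subspaces, we obtain
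\[
k\sigma\ge2\psi(d)-\psi(d+e)-\psi(d-e)\ge\left(2-\sqrt{5/4}-\sqrt{3/4}\right)\psi(d)\ge\frac{\psi(d)}{64}.
\]
Hence $\sigma^2\ge10\theta k/(4096N)$, contrary to the assumption.
\end{proof}

The second ingredient bounds matrix coefficients in terms of rank, in the spirit of \cite{GH}. Fix a non-trivial additive character $\omega$ of $\fq$, and view $(V^*)^K$ as the space of $K\times N$ matrices. The Fourier transform
\[
\hat F(\xi)=q^{-KN/2}\sum_{u\in V^K}F(u)\,\overline{\omega(\tr\xi u)}
\]
is unitary and $G$-equivariant.

\begin{lem}\label{lem:coeff}
Let $K\le N/8$, and let $F_1,F_2\in\ell^2(V^K)$ have norm at most $1$. If $F_1$ and $\hat F_2$ are supported on matrices of rank at least $7K/8$, then
\[
\frac1{|G|}\sum_{h\in G}|\langle hF_1,F_2\rangle|^2\le4q\cdot q^{-KN/4}.
\]
\end{lem}

\begin{proof}
For an arbitrary $N\times N$ matrix $h$, put
\[
c(h)=\sum_uF_1(u)\overline{F_2(hu)}=q^{-KN/2}\sum_{u,\xi}F_1(u)\,\overline{\hat F_2(\xi)\,\omega(\tr hu\xi)}.
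\]
On $G$ this equals $\langle hF_1,F_2\rangle$. By Parseval and Cauchy--Schwarz, the average of $|c|^2$ over all matrices is at most $q^{-KN}$ times the largest number of pairs $(u,\xi)$ in the supports that have a given product $Y=u\xi$.

Such a product has rank $r\ge3K/4$. Let $B$ be an $N\times r$ matrix whose columns are a basis of the image of $Y$. Then $uC=B$ for some $K\times r$ matrix $C$ of rank $r$, and each $C$ allows $q^{N(K-r)}$ matrices $u$. So there are at most $q^{K^2+KN/4}$ choices for $u$, and likewise for $\xi$. The average of $|c|^2$ is thus at most $q^{2K^2-KN/2}\le q^{-KN/4}$. Finally, $G$ has density at least $1/(4q)$ among all matrices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\theta=1/128$, $\beta=\theta^2/160$ and $\delta=\beta/8$. With probability at least $1-\eta$, the pair $x,y$ satisfies the conclusions of Lemma \ref{lem:dimexp} and of Proposition \ref{prop:count}, the latter applied with $\delta$ and $\eta/2$. Put $\varepsilon=\min(\varepsilon_0,\theta/500)$. Let $\pi$ be an irrep of level $k\ge1$, and let $\lambda=\gap_{x,y}(\pi)$.

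Suppose first that $k>\beta N$. By \cite[Thm.~1.3]{GLT}, $\dim\pi\ge q^{k(N-k)}/(q-1)$, and $\dim\pi>q^{N^2/4-2}/(q-1)$ if $k\ge N/2$. So $\dim\pi>|G|^\delta$ for large $N$. The eigenvalue $\lambda$ has multiplicity at least $\dim\pi$ in $\ell^2(G)$, and therefore $\lambda>\varepsilon_0\ge\varepsilon k/N$.

Now let $k\le\beta N$, and assume towards a contradiction that $\lambda<\varepsilon k/N$. Take a $\lambda$-eigenfunction in a copy of $\pi$ inside $\ell^2(V^k)$. Passing to its real or imaginary part, we obtain a real unit eigenfunction $f$ in the sum of the isotypic components of $\pi$ and $\bar\pi$, both of which have level $k$. Every orbit of linearly dependent $k$-tuples, of vectors or of covectors, supports only irreps of level less than $k$. Hence both $f$ and $\hat f$ are supported on linearly independent tuples.

Put $m=\lfloor2\beta N/k\rfloor$ and $K=mk$, so that $\beta N\le K\le2\beta N$. Let $F=f^{\otimes m}\in\ell^2(V^K)$. For $g\in\{x,y\}$ we have $\langle gf,f\rangle\in[0,1]$, and so
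\[
\|gF-F\|^2=2\left(1-\langle gf,f\rangle^m\right)\le m\|gf-f\|^2.
\]
Thus $\langle\Delta_{x,y}F,F\rangle\le m\lambda\le\varepsilon_0/4$. Let $P=\sum_hp(h)h\in\mathbb{C}[G]$ be the spectral projection of $\Delta_{x,y}$ onto $[0,\varepsilon_0]$. Then $\langle PF,F\rangle\ge\frac34$.

Let $Z$ be the span of a tuple drawn from the probability measure $|f|^2$. The laws of $Z$ and $gZ$ are at total variation distance at most $\|gf-f\|\le\sqrt\lambda$. By Lemma \ref{lem:spread}, $\E\dim(Z\cap U)\le\theta k$ whenever $\dim U\le2\beta N$. A sample from $|F|^2$ consists of $m$ independent samples from $|f|^2$. Adding them one at a time, we see that its expected rank is at least $(1-\theta)K$. So its rank is below $7K/8$ with probability at most $8\theta=\frac1{16}$. The same reasoning applies to $\hat F=\hat f^{\otimes m}$.

Truncating $F$ and $\hat F$ accordingly, we obtain $F_1,F_2$ as in Lemma \ref{lem:coeff} with $\|F-F_i\|\le\frac14$. Hence $|\langle PF_1,F_2\rangle|\ge\frac14$. On the other hand, $|G|\sum_h|p(h)|^2$ is the rank of $P$ on $\ell^2(G)$, which is at most $|G|^\delta$. By Cauchy--Schwarz and Lemma \ref{lem:coeff},
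\[
|\langle PF_1,F_2\rangle|^2\le|G|^\delta\cdot4q\cdot q^{-\beta N^2/4}\le4q\cdot q^{-\beta N^2/8}.
\]
This is a contradiction for large $N$, and proves the first item.

The dimensions of the irreps of level $k$ sum to at most $q^{kN}$. By Fourier inversion on $G$,
\[
d_{x,y}(t)\le\sum_{\pi\ne\mathrm{triv}}(\dim\pi)^2\left(1-\tfrac18\gap_{x,y}(\pi)\right)^t\le\sum_{k\ge1}q^{2kN}e^{-\varepsilon kt/(8N)}.
\]
For $t\ge32\varepsilon^{-1}N^2\log q$, the right hand side is at most $\sum_{k\ge1}q^{-2kN}\le q^{-N}$.
\end{proof}

\section{Corollaries of the main result}\label{sec:cor}

Adding generators only increases the Laplacian, and the irreps of a quotient of $G$ are irreps of $G$. So Theorem \ref{thm:main} holds as well for any fixed number $r\ge2$ of random generators, and for $\mathrm{PSL}_N(q)$. In the next two corollaries, $x,y$ is a pair satisfying its conclusions.

\begin{cor}
Every irrep of $G$ satisfies
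\[
\gap_{x,y}(\pi)\ge\varepsilon\,\frac{\log_q\dim\pi}{N^2}.
\]
In particular, for fixed $\delta>0$, the irreps of dimension at least $|G|^\delta$ have a uniform spectral gap. On every transitive $G$-set, the walk has relaxation time $O(N)$.
\end{cor}

\begin{proof}
An irrep of level $k$ has dimension at most $q^{kN}$, and a non-trivial irrep has level at least $1$.
\end{proof}

\begin{cor}
The walk on $G$ exhibits $\ell^\infty$-cutoff. Namely, for fixed $A\ge2$, the first time at which $d_{x,y}(t)\le A$ is of order $N^2$, and $O(N\log A)$ further steps bring $d_{x,y}$ below $1/A$.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and the bound $\mu_{x,y}^t(1)\ge2^{-t}$. The function $|G|\mu_{x,y}^t-1$ is positive definite, so its absolute value is maximal at the identity. Hence $d_{x,y}(t)$ is the trace of $\mu_{x,y}^t$ on $\ell^2_0(G)$, and $d_{x,y}(t+s)\le e^{-\varepsilon s/(8N)}d_{x,y}(t)$.
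\end{proof}

\begin{cor}
Fix $k$. With probability tending to $1$, two random elements of $\GL_N(q)$ generate expander Schreier graphs on $X_k$, on the $k$-dimensional subspaces of $V$, and on every conjugacy class of elements $t$ with $\operatorname{rank}(t-1)\le k$.
\end{cor}

\begin{proof}
For large $N$, each of these sets is a quotient of a $G$-orbit in $V^k\times(V^*)^k$. Apply Theorem \ref{thm:stable} with $2k$ in place of $k$.
\end{proof}

\section{Analogies with the symmetric group}\label{sec:sym}

For the symmetric group $S_N$, the analog of Theorem \ref{thm:stable} is the expansion of random permutations on $k$-tuples \cite{FJRST}. There even the optimal gap is known \cite{BC}. The analog of $X_k$ has about $N^k$ points, so the trace method needs words of length $O(\log N)$, and their trajectories reveal only a tiny part of the permutations.

In the linear case $|X_k|$ is about $q^{kN}$, while $N$ free queries already determine a matrix. The powers of $x$ in Lemma \ref{lem:words} get around this, at the price of a constant that depends on $q$ and $k$. Whether the optimal gap holds in the linear case is not addressed by our method.

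Expansion on tuples was used to bound the diameter and mixing time of $S_N$ in \cite{HSZ}, and the diameter of classical groups in \cite{EJ}. Those arguments first write an element of small support as a word in the generators, and then pay for the length of that word every time it is used. The twists $t_i$ also have small support, but they are never written as words. They appear only as the difference between two pairs of generators with the same law. This is why the argument loses no more than a constant factor in the mixing time.

\end{document}
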